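# Obstructions to nonnegative curvature on vector bundles over round spheres and biquotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the converse of the Soul Theorem fails for round souls. For every $k\ge1$, all but finitely many vector bundles of rank $2k+1$ over $S^{4k}$ admit no complete metric of nonnegative sectional curvature whose soul is round or almost round. We also show that the stable converse fails for the biquotient $\mathbb{CP}^2\#\mathbb{CP}^2$ as soul: exactly the stable classes of biquotient bundles occur.

## 1. Introduction

A complete open manifold $M$ with $\sec\ge0$ is diffeomorphic to the normal bundle of a compact totally geodesic submanifold, its *soul* [CG]. Cheeger and Gromoll asked which bundles occur, in particular over the standard sphere.

**Previous results.**

- Every bundle over $S^n$ occurs after adding a trivial bundle, and the soul can be taken round (Rigas [Ri]; see also [Go]). For other bases see [GZ2, GoZ, AGZ, Sh].
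- Every bundle over $S^n$, $n\le5$, occurs for some metric on the soul (Grove–Ziller [GZ1]).
- The known counterexamples have infinite fundamental group [OW, BK1, BK2]. The known finiteness theorems for normal bundles of simply connected souls assume extra bounds on the ambient geometry, such as an upper curvature bound near the soul [GW1, BK3].
- Over $B=\mathbb{CP}^2\#\mathbb{CP}^2=(S^3\times S^3)/\!/T^2$, the *biquotient bundles* $(S^3\times S^3)\times_{T^2}V$ occur [GZ2]. DeVito and González-Álvaro [DG] showed that no nontrivial one has an inverse of the same kind, which defeats the K-theoretic approach to the stable question. The case of the tangent bundle $TB$ is left open in [ADG].

**New results.** Our hypotheses concern only the intrinsic metric of the soul.

**Theorem A.** *For every $k\ge1$ there are $\varepsilon>0$ and $C$ with the following property. Let $M^{6k+1}$ be complete and open with $\sec\ge0$. Suppose its soul $S$ is simply connected, has dimension $4k$, and satisfies $1-\varepsilon\le\sec_S\le1$. Then*
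$$|\langle p_k(TM),[S]\rangle|\le C.$$
*Consequently, among the infinitely many bundles of rank $2k+1$ over $S^{4k}$, only finitely many have a total space admitting a complete metric with $\sec\ge0$ and a round, or $(1-\varepsilon)$-pinched, soul.*

To my knowledge this is the first obstruction for a positively curved soul. It shows that Rigas's stabilization is necessary for round souls. It also shows that almost all of the Grove–Ziller $\mathbb R^3$-bundles over $S^4$ admit $\sec\ge0$ but never with an almost round soul.

**Theorem B.** *Orient $B$ so that its intersection form is positive. For a real vector bundle $E\to B$ the following are equivalent.*

1. *Some $E\times\mathbb R^l$ has a complete metric with $\sec\ge0$ whose soul admits an effective isometric $T^2$-action.*
2. *$E$ is stably isomorphic to a biquotient bundle.*
3. *$p_1(E)>0$, or $E$ is stably trivial.*

*Moreover, $TB$ has no complete metric with $\sec\ge0$ and such a soul.*

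The biquotient metric has a $T^2$-action, and the action need not extend off the soul. So the inverses missing in [DG] cannot be realized over this soul by any construction.

We do not settle whether some bundle over a simply connected nonnegatively curved manifold is obstructed for *every* soul metric. For $k=1$, Theorem A is false without a hypothesis on the soul, by [GZ1]. Our constants are not effective.

Theorem A follows from a curvature estimate.

**Theorem C.** *Let $n\ge3$ and let $r\ge3$ be odd. There are $\varepsilon,\Lambda>0$ with the following property. Let $S^n$ be a simply connected soul of codimension $r$ with $1-\varepsilon\le\sec_S\le1$. Then either its normal curvature has norm at most $\Lambda$ everywhere, or the structure group of its normal bundle reduces to a closed subgroup of $O(r)$ that is not transitive on 2-planes.*

**Method.** We start from Tapp's soul inequality [Ta]. If the normal curvature blows up, its eigenvalues converge to a multivalued closed 2-form, which we identify in §4. This extends a rigidity found by Gromoll and Tapp on $S^2\times\mathbb R^2$ [GT]. The limit gives an approximate splitting of the bundle near one great circle. In §5 we use the large curvature to show that this splitting is exactly parallel. In §6 we continue it over the sphere by layer stripping, as in support theorems for the X-ray transform.

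## 2. Theorem C implies Theorem A

For small $\varepsilon$, $S$ is a homotopy sphere. Thus $p_k(TS)=0$ by the signature theorem, and $p_k(TM)|_S=p_k(E)$ for the normal bundle $E$. We use rational coefficients and assume $p_k(E)\ne0$.

Suppose $E$ reduces to a closed subgroup $H$, which we may take connected. Let $O$ be an $H$-orbit in the Grassmannian of oriented 2-planes in $\mathbb R^{2k+1}$. This Grassmannian is connected and has dimension $4k-2$. Let $V\to S$ be the associated $O$-bundle. By the Wang sequence, both
$$H^{4k}(S)\to H^{4k}(V)\qquad\text{and}\qquad H^{4k-2}(V)\to H^{4k-2}(O)$$
are injective.

On $V$ we have $E=L\oplus E'$, where $L$ is an oriented plane bundle with Euler class $e$. Since $E'$ has rank $2k-1$,
$$0=p_k(E')=p_k(E)+(-1)^ke^{2k}.$$
Hence $e^{2k-1}\neq0$, so $\dim O=4k-2$ and $H$ is transitive on 2-planes.

Theorem C therefore bounds the normal curvature, and Chern–Weil theory bounds $p_k(E)$.

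Finally, $p_k:\pi_{4k}(BSO(2k+1))\to\mathbb Z$ has finite kernel and infinite image. Any soul in the total space of such a bundle is a homotopy $4k$-sphere generating $H_{4k}$. This gives the last assertion. ∎

## 3. A priori estimates

Suppose Theorem C fails. Then there are souls $S_j$ with pinching tending to $1$ whose normal bundles $E_j$ admit no reduction of the stated kind, and whose normal curvatures $\Omega_j$ satisfy $\lambda_j=\max|\Omega_j|\to\infty$.

By Klingenberg's injectivity radius estimate and Cheeger–Gromov compactness [Pe], we may assume $S_j=(S^n,g_j)$ with $g_j$ converging in $C^1$ to the unit round metric. Then geodesics converge to great circles.

We suppress $j$ and pass to subsequences freely. Constants $C,c>0$ are independent of $j$, and $o(\cdot)$ refers to $j\to\infty$. Norms are Hilbert–Schmidt norms. Along a geodesic, all bundles are trivialized by parallel transport.

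Let $R^v$ be the restriction of the ambient curvature tensor to $E$. For a curvature tensor $L$ on $E$ and orthonormal $v,w$, write $L(v,w)$ for its sectional curvature. The *soul inequality* [Ta] states that, for orthonormal tangent vectors $X,Y$,
$$\langle(\nabla_X\Omega)(X,Y)v,w\rangle^2\le\Big(|\langle\Omega(X,\cdot)v,w\rangle|^2+\tfrac23(\nabla^2_{X,X}R^v)(v,w)\Big)\sec_S(X,Y).$$

Put $F=\Omega/\lambda$ and $K=\frac{2}{3\lambda^2}R^v$. Along a unit speed geodesic $\gamma$, put $A=F(\gamma',\cdot)$, a tuple of skew endomorphisms. Since $0<\sec_S\le1$,
$$G(v,w):=K''(v,w)+|\langle Av,w\rangle|^2\ \ge\ |\langle A'v,w\rangle|^2. \tag{1}$$
Let $f$ be the scalar curvature of $K$. Summing (1) over pairs from an orthonormal basis gives
$$h:=f''+|A|^2\ge|A'|^2,\qquad 0\le G(v,w)\le h. \tag{2}$$
Adding a parallel constant curvature tensor to $K$, we arrange that $\max f=0$.

For a 3-tensor $T$, let $\mathcal E(T)$ be the average of $|T(X,X,\cdot)|^2$ over unit vectors $X$, and put $(\operatorname{tr}T)_c=\sum_aT_{aac}$. If $T_{abc}$ is skew in $b,c$ and has zero cyclic sum, then
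$$\sum T_{abc}T_{bac}=\tfrac12|T|^2,\qquad n(n+2)\,\mathcal E(T)=|\operatorname{tr}T|^2+\tfrac32|T|^2. \tag{3}$$
This applies to $\nabla F$ by the Bianchi identity.

**Lemma 1.**

- (a) $|f|+|df|\le C$, *and* $\int_Ih\le C(1+|I|)$ *on every geodesic segment* $I$.
- (b) $|K|+|\nabla K|\le C$.
- (c) $\int_{B_s}|\nabla F|^2\le Cs^{n-1}$ *on every ball of radius* $s\le1$.
- (d) *The commutators* $[F_{ab},F_{cd}]$ *tend to zero uniformly.*

*Proof.* (a) We have $f''\ge-1$ along every geodesic. Starting at a maximum point bounds $|f|$. Then $f(\pm1)\ge f(0)\pm f'(0)-\frac12$ bounds $df$. Now integrate the definition of $h$.

(b) Sectional curvatures control a curvature tensor, so $|K''|\le C(1+h)$. Put $\mu=\max|K|$. Taylor's formula on segments of length $T\ge1$ gives $|\nabla K|\le C(\mu/T+T)$. Hence $|\nabla K|\le C(1+\sqrt\mu)$.

Suppose $\mu\to\infty$. Then $|\nabla(K/\mu)|\to0$. So all values of $K/\mu$ in orthonormal frames approach the $O(r)$-orbit of a single tensor $K_0$ with norm one and zero scalar curvature. Equivariant projection to this orbit reduces the structure group to the stabilizer of $K_0$. The sectional curvature of $K_0$ is nonconstant, so the stabilizer is not transitive on 2-planes. This contradicts our assumption.

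(c) By (2) and (a), $\int_0^s|A'|^2\le C$ on every geodesic. Integrate over the unit vectors based in $B_{2s}$. Invariance of the Liouville measure gives $s\int_{B_s}\mathcal E(\nabla F)\le Cs^n$. Apply (3).

(d) The Ricci identity reads
$$\lambda[F_{ab},F_{cd}]=(\nabla_a\nabla_b-\nabla_b\nabla_a)F_{cd}+O(1).$$
Pair with $[F_{ab},F_{cd}]$ and integrate by parts. For $\varphi=\sum|[F_{ab},F_{cd}]|^2$ this gives $\lambda\int\varphi\le C\int(1+|\nabla F|^2)\le C$. Since $|d\varphi|\le C|\nabla F|$, part (c) and Morrey's lemma bound $\varphi$ in $C^{1/2}$. Thus $\varphi\to0$ uniformly. ∎

## 4. The limit spectrum

For a constant bivector $\sigma$ in a chart, the ordered eigenvalues of $-iF(\sigma)$ have gradient at most $C(1+|\nabla F|)$. They are therefore bounded in $W^{1,2}\cap C^{1/2}$, and we may assume that they converge locally uniformly for all $\sigma$.

By Lemma 1(d), any limit of $F_j(x_j)$ with $x_j\to x$ is a commuting family. Its joint eigenvalues are $i\omega_1(x),\dots,i\omega_r(x)$, with $\omega_\nu(x)\in\Lambda^2T_x^*S^n$. The unordered tuple $\omega(x)$ is determined by the limits of the ordered eigenvalues. It is continuous in $x$, invariant under a change of sign, and not identically zero.

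The ordered values of each $\omega(\sigma)$ lie in $W^{1,2}$. So $\omega$ is an $r$-valued $W^{1,2}$ map in Almgren's sense. Such maps are approximately differentiable almost everywhere and satisfy the chain rule, and coinciding sheets have the same derivative [DS, Ch. 2].

**Proposition 2.** *There are constant skew forms $\Xi_1,\dots,\Xi_r$ on $\mathbb R^{n+1}$ such that $\omega(x)=\{\Xi_\nu|_{T_xS^n}\}$ for all $x$.*

*Proof.* Put
$$I_0=\int\sum|\omega_\nu|^2,\qquad I_1=\int\sum|\operatorname{tr}\nabla\omega_\nu|^2,\qquad I_2=\int\sum|\nabla\omega_\nu|^2.$$

*Step 1: $d\omega_\nu=0$ almost everywhere, and*
$$I_1+\tfrac32I_2\le(n+2)I_0. \tag{4}$$

Suppose $\omega(x_0)$ has $l$ distinct values, with multiplicities $d_1,\dots,d_l$. Choose $\sigma$ separating them. On a neighbourhood $V$ of $x_0$, the eigenvalues of $-iF(\sigma)$ form $l$ separated clusters. Their spectral projections $P_\alpha$ satisfy $|\nabla P_\alpha|\le C(1+|\nabla F|)$ and $[P_\alpha,F]=o(1)$.

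The forms $\operatorname{tr}(P_\alpha F)/(id_\alpha)$ converge uniformly to the cluster means $\bar\omega_\alpha$. Since $\nabla P_\alpha$ is off-diagonal for $P_\alpha$, we have $\operatorname{tr}((\nabla P_\alpha)F)\to0$ in $L^2$. Therefore
$$\operatorname{tr}(P_\alpha\nabla F)/(id_\alpha)\rightharpoonup\nabla\bar\omega_\alpha\quad\text{in }L^2(V).$$
The Bianchi identity gives $d\bar\omega_\alpha=0$. Cauchy–Schwarz and lower semicontinuity give, for Borel sets $Z\subset V$,
$$\int_Z\sum d_\alpha\,\mathcal E(\nabla\bar\omega_\alpha)\le\liminf\int_Z\mathcal E(\nabla F).$$

On the subset of $V$ where $\omega$ has exactly $l$ distinct values, the sheets equal the $\bar\omega_\alpha$. Their derivatives then agree almost everywhere on that subset. Countably many such subsets cover $S^n$. Making them disjoint and summing yields
$$\int\sum\mathcal E(\nabla\omega_\nu)\le\liminf\int\mathcal E(\nabla F).$$
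Integrating (2) over the unit tangent bundle gives $\int\mathcal E(\nabla F)\le\frac1n\int|F|^2$. Now (3) gives (4).

*Step 2: the Bochner identity*
$$I_1=\tfrac12I_2+(n-2)I_0. \tag{5}$$

For a smooth 2-form on the unit sphere,
$$\nabla_a(\omega_{bc}\nabla_b\omega_{ac}-\omega_{ac}\nabla_b\omega_{bc})=\nabla_a\omega_{bc}\nabla_b\omega_{ac}-|\operatorname{tr}\nabla\omega|^2+(n-2)|\omega|^2.$$
With (3), this gives (5) for smooth closed forms. In coordinates, the coefficient of $\omega^p\partial_b\omega^q$ in the parenthesis is skew in $a,b$. So the identity, summed over sheets, remains valid for multivalued forms once we know that
$$d\Big(\sum_\nu u^p_\nu\,du^q_\nu\Big)=\sum_\nu du^p_\nu\wedge du^q_\nu \tag{6}$$
as distributions, for every continuous $r$-valued $W^{1,2}$ map $u$ with components $u^p$.

We prove (6) by induction on $r$. The case $r=1$ is standard. Subtracting the mean, we may assume $\sum u_\nu=0$, because the cross terms cancel. Where $|u|>0$, the map splits locally into maps with fewer values, so (6) holds there. Multiply a test form by $\chi(|u|/s)$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The derivative of the cutoff contributes at most $C\int_{\{s\le|u|\le2s\}}|du|^2$, which tends to zero with $s$. Since $du=0$ almost everywhere on $\{u=0\}$, (6) follows.

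*Step 3: rigidity.* Eliminating $I_0$ from (4) and (5), using $n\ge3$, gives $I_2\le\frac2{n-1}I_1$. Pointwise we have $|T|^2\ge\frac2{n-1}|\operatorname{tr}T|^2$, with equality only if
$$T(X,Y,Z)=\langle X,Y\rangle\xi(Z)-\langle X,Z\rangle\xi(Y)$$
for some 1-form $\xi$. Hence, almost everywhere, $(\nabla_X\omega_\nu)(Y,Z)=0$ whenever $X\perp Y,Z$.

For independent $Y,Z\in\mathbb R^{n+1}$, the unit vectors $x\perp Y,Z$ form a connected sphere along which $Y,Z$ are parallel. By the chain rule and continuity,
$$p(\tau;Y,Z)=\prod_\nu\big(\tau-\omega_\nu(x)(Y,Z)\big)$$
does not depend on the choice of $x\perp Y,Z$. This is trivially true for dependent $Y,Z$ as well.

Any three vectors have a common unit normal. So $p$ splits into factors affine in $t$ along every line $Y+tY'$, and likewise in $Z$. Thus $p$ is separately polynomial of bounded degree, and hence a polynomial.

Near a point $(Y,Z)$ where the number of distinct roots is maximal, the roots are smooth functions. They are affine along lines and homogeneous of degree one in each variable, so they are bilinear. Therefore $p=\prod(\tau-\Xi_\nu(Y,Z))$ identically, with $\Xi_\nu$ bilinear. Setting $Y=Z$ shows that the $\Xi_\nu$ are skew. Unique factorization completes the proof. ∎

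**The approximate splitting.** The tuple $\{\Xi_\nu\}$ is invariant under sign change, and $r$ is odd. So the number $m$ of zero forms satisfies $0<m<r$. This is the only use of the parity of $r$.

For a nonzero skew map $\Xi$ of $\mathbb R^{n+1}$, the vectors $e_0,e_1,\Xi e_0,\Xi e_1$ are independent for generic $e_0,e_1$, since $n+1\ge4$. So there is a great circle $\gamma_0$ along which $\Xi_\nu(\gamma_0',\cdot)|_{TS^n}$ never vanishes, for every $\Xi_\nu\neq0$.

Write $x=(z,y)\in\mathbb C\times\mathbb R^{n-1}$, with $\gamma_0=\{y=0\}$. Call a unit vector $X\in T_xS^n$ *admissible* if
$$|y(x)|^2+|dy(X)|^2\le4\eta^2.$$
Fix $\eta>0$ so small that $|\Xi_\nu(X,\cdot)|_{T_xS^n}|\ge c$ for admissible $X$ and $\Xi_\nu\ne0$. A geodesic segment is admissible if all its velocities are. Put $U=\{|y|<\eta\}$.

For a tuple $T$ of skew endomorphisms, let $\pi(T)$ be the spectral projection of $-\sum T_a^2$ belonging to its $m$ smallest eigenvalues, when these are separated from the rest. For large $j$,
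$$\Pi:=\pi(F)$$
is a smooth field of projections on $\{|y|\le2\eta\}$, and $F\Pi=o(1)$.

**Lemma 3.**

- (a) *If $I_j$ are geodesic segments of length $o(1)$, then $\int_{I_j}h=o(1)$.*
- (b) *Along admissible segments of length at most $1$, the oscillation of $\Pi$ in a parallel frame is $o(1)$, uniformly.*

*Proof.* Consider any sequence of complete geodesics converging to a great circle $\gamma$. By Lemma 1(a), we may assume that $f_j\to f$ uniformly on $S^n$, and that $A_j\to A$ locally uniformly and weakly in $W^{1,2}_{\rm loc}(\mathbb R)$.

The limit $A(t)$ is a commuting tuple with joint eigenvalues $ia_\nu(t)$, where $a_\nu=\Xi_\nu(\gamma',\cdot)|_{TS^n}$. These satisfy $a_\nu''=-a_\nu$. Off a discrete set, the joint eigenprojections of $A$ are locally $W^{1,2}$, and the diagonal blocks of $A'$ are the scalars $ia_\nu'$. So (2) gives, as distributions,
$$\lim h_j=f''+\sum|a_\nu|^2\ \ge\ |A'|^2\ \ge\ \sum|a_\nu'|^2.$$
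The two outer expressions are $2\pi$-periodic and have the same integral over a period. So equality holds throughout.

The nonnegative measures $h_j\,dt$ thus converge to a measure without atoms, which proves (a).

Equality also shows that $A'$ is block diagonal. On a limit of admissible segments, $\Pi_j$ converges uniformly to the projection $\Pi$ onto the common kernel of $A$, and $A'\Pi=0$. Differentiating $A\Pi=0$ gives $\Pi'=\Pi\Pi'$. By symmetry, $\Pi'=\Pi\Pi'\Pi=0$. This proves (b). ∎

## 5. The splitting is exactly parallel near $\gamma_0$

For a rank $m$ orthogonal projection $P$ of $E_x$, write $T^P=(1-P)TP$. For a curvature tensor $L$, put
$$L[P]=\sum L(v_\alpha,w_\beta),$$
summed over orthonormal bases of $\operatorname{im}P$ and $\ker P$. This is a quadratic polynomial in $P$. Let $\partial L[P]\in\operatorname{Hom}(\operatorname{im}P,\ker P)\subset\operatorname{End}E_x$ be its gradient on the Grassmannian.

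By (1),
$$G[P]:=K''[P]+|A^P|^2\ge|(A')^P|^2. \tag{7}$$
The function $G[\cdot]$ is a quadratic polynomial with values in $[0,h]$ on the Grassmannian, so its Hessian is at most $Ch$. Nonnegativity then gives
$$|\partial G[P]|^2\le Ch\,G[P]. \tag{8}$$

We also need two estimates for $\pi$. Let $T,T_0,T_1$ be near a tuple whose common kernel has dimension exactly $m$. Let $P$ be near the projection onto that kernel. Then $\pi$ is smooth, and $\pi(T)=P$ whenever $T^P=0$. Integrating $d\pi$ from the block diagonal part of $T$ to $T$ gives
$$|\pi(T)-P|\le C|T^P|,\qquad |\pi(T_1)-\pi(T_0)|\le C\big(|T_1^P-T_0^P|+|T_1-T_0|\,|T_0^P|\big). \tag{9}$$
By compactness and Lemma 3(b), these hold with uniform constants in all uses below.

For a unit vector $X\in T_xS^n$, define
$$D_X(P)=\big(F(X,\cdot)^P,\ \partial(\nabla_XK)[P],\ \partial K[P]\big).$$
By Lemma 1(b), $D_X$ is uniformly Lipschitz in $P$. On $\bar U$, put
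$$\kappa=K[\Pi],\qquad \zeta(X)=(\nabla_XK)[\Pi],$$
$$\beta=\max_{\bar U,\,|X|=1}|D_X(\Pi)|,\qquad N=\beta+\max_{\bar U}|\zeta|^{1/2}.$$
We shall prove that $N=0$ for large $j$.

**Lemma 4.** *There is $\delta>0$ with the following property. Take an admissible segment of length $l\le\delta$, with endpoints $x,x'\in\bar U$ and end velocities $X,X'$. Let $P$ be parallel along it with $P(0)=\Pi_x$, and put $e=\int_0^lG[P]$. Then*
$$\sup|A^P|+|P(l)-\Pi_{x'}|\le C(\beta+\sqrt{le}), \tag{10}$$
$$0\le e\le2\big(\zeta(X')-\zeta(X)\big)+C\beta^2, \tag{11}$$
$$|\kappa(x')-\kappa(x)-l\,\zeta(X)|\le C(\beta^2+e). \tag{12}$$

*Proof.* By (7), $|A^P|\le\beta+\sqrt{le}$. Comparing both $P(l)$ and $\Pi_{x'}$ with $\pi(A(l))$ through (9) gives (10).

Put $\psi(t)=K[P(t)]$. Then $\psi(0)=\kappa(x)$, $\psi'(0)=\zeta(X)$ and $\psi''=G[P]-|A^P|^2$. Taylor expansion on the Grassmannian at $\Pi_{x'}$, together with (10), gives
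$$|\psi(l)-\kappa(x')|+|\psi'(l)-\zeta(X')|\le C(\beta^2+le).$$
Integrating $\psi''$ once gives $e\le\zeta(X')-\zeta(X)+C(\beta^2+le)$. This is (11) when $C\delta\le\frac12$. Integrating twice gives (12). ∎

Let $X_0(x)=(iz/|z|,0)$. The great circle through $x$ in this direction has $y(t)=y(x)\cos t$. So there are $\vartheta>0$ and a compact set $U'\subset U$ with the following property for large $j$. If $x\in\bar U$ and $|X-X_0(x)|<\vartheta$, then the segment of length $\delta$ with midpoint $x$ and direction $X$ is admissible and has its endpoints in $U'$. Call such unit vectors $X$ *axial*.

In the next two lemmas we suppose that $N>0$ along a subsequence.

**Lemma 5.** $\beta=o(N)$.

*Proof.* For axial $X$, put $\Pi_X=\pi(F(X,\cdot))$ and $u(X)=D_X(\Pi_X)$. Let $X,X'$ be nearby axial vectors at the same point. Applying (9) with $P=\Pi$ gives
$$|\Pi_X-\Pi|\le CN,\qquad |\Pi_X-\Pi_{X'}|\le CN|X-X'|.$$
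The first two components of $D_X$ are linear in $X$, and the third does not depend on $X$. Hence
$$|u(X)|\le CN,\qquad |u(X)-u(X')|\le CN|X-X'|. \tag{13}$$

*Step 1: $u$ is almost parallel on short segments.* Let $J$ be a segment of length $o(1)$ with axial end velocities $X,X'$. We claim that, in a parallel frame,
$$u(X')-u(X)=o(N). \tag{14}$$

Extend $J$ to an admissible segment $I$ of length $\delta$ with endpoints in $U'$. Take $P$ along $I$ as in Lemma 4. Then $e\le CN^2$ and $|A^P|\le CN$. By (8),
$$|\partial K''[P]|\le C\sqrt{h\,G[P]}+CN.$$
Integrating gives $|\partial K'[P]|\le CN$ on $I$. By Cauchy–Schwarz, (7) and Lemma 3(a),
$$|D_{X'}(P)-D_X(P)|\le\int_J\big(|(A')^P|+|\partial K''[P]|+|\partial K'[P]|\big)=o(N).$$
Then (9) gives $\Pi_X-P=O(N)$ and $\Pi_{X'}-\Pi_X=o(N)$.

The oscillations of $A$, $K'$ and $K$ on $J$ are $o(1)$, by (2) and Lemma 3(a). So $D_{X'}-D_X$ has Lipschitz constant $o(1)$ on the Grassmannian. Write
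$$u(X')-u(X)=\big[D_{X'}(\Pi_{X'})-D_{X'}(\Pi_X)\big]+(D_{X'}-D_X)(\Pi_X).$$
Both terms are $o(N)$, which proves (14).

*Step 2: a small loop with nontrivial holonomy.* Let $\beta$ be attained at $x_j\to x_\infty\in\bar U$. Identify tangent spaces using converging orthonormal frames, and assume $F_j(x_j)\to F_0$. If $x_\infty\in\partial U$, call a vector *inward* if it points strictly into $U$. Otherwise call every vector inward.

Fix an inward unit vector $X$ with $|X-X_0(x_\infty)|<\vartheta/2$. Choose an inward vector $v$, and a vector $w$, such that $0<|\Xi_\nu(v,w)|<1$ for all $\Xi_\nu\ne0$.

For a large fixed $R$, consider the geodesic quadrilateral whose vertices, in cyclic order, are the images of
$$0,\qquad RX,\qquad v,\qquad RX+w$$
under $\xi\mapsto\exp_{x_j}(\lambda^{-1/2}\xi)$. For large $j$ its vertices lie in $\bar U$. Each of its four sides, suitably oriented, has direction $X+O(1/R)+o(1)$.

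Let $H$ be its holonomy, acting on tensors. Apply (14) along the sides and (13) at the vertices. This gives
$$|Hu(X)-u(X)|\le CN/R+o(N), \tag{15}$$
with $C$ independent of $R$.

We compute $H$ in the radial gauge at $x_j$. In this gauge the connection form is a radial integral of $\lambda F(\gamma',\cdot)=\lambda A$, evaluated on Jacobi fields. Since $\int_0^1|A'|^2\le C$, we have $A(t)=A(0)+O(t^{1/2})$ on every radial geodesic. So in the coordinate $\xi$ the connection form converges locally uniformly to $\frac12F_0(\xi,d\xi)$.

The components of $F_0$ commute. The holonomy in $E$ therefore converges to
$$H_0=\exp\big(-\tfrac12F_0(v,w)\big),$$
while the holonomy in $TS^n$ tends to the identity.

The map $H_0$ is the identity on the common kernel of $F_0$, and has no eigenvalue $1$ on its orthogonal complement. All components of $u(X)$ map $\operatorname{im}\Pi_X$ to $\ker\Pi_X$. Hence $|Hu(X)-u(X)|\ge c|u(X)|$ for large $j$. Letting $j\to\infty$ and then $R\to\infty$ in (15), we obtain $u(X)=o(N)$ at $x_j$.

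*Step 3: comparing directions.* Choose a basis $X_1,\dots,X_n$ of vectors as in Step 2, such that $\Xi_\nu(X_1,X_s)\ne0$ for $s\ge2$ and $\Xi_\nu\ne0$.

By Step 2, the endomorphism $T=F(X_1,X_s)$ satisfies $T^P=o(N)$ both for $P=\Pi_{X_1}$ and for $P=\Pi_{X_s}$. By (9), both projections equal $\pi(T)+o(N)$. It follows that $F^{\Pi_{X_1}}=o(N)$, and (9) gives $\Pi-\Pi_{X_s}=o(N)$ for all $s$. Thus $D_{X_s}(\Pi)=o(N)$ for all $s$, and $\beta=o(N)$. ∎

**Lemma 6.** $\max_{\bar U}|\zeta|=o(N^2)$.

*Proof.* Take a round great circle contained in $\bar U$. Mark a fixed number of equally spaced points on it, less than $\delta/2$ apart, and join consecutive points by $g_j$-geodesics. These sides are admissible, and their end velocities differ by $o(1)$ from those of the circle.

Let $\zeta_i$ be the value of $\zeta$ on the velocity of the circle at the $i$-th point. By (11) and Lemma 5,
$$0\le e_i\le2(\zeta_{i+1}-\zeta_i)+o(N^2).$$
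Summing cyclically shows that all $e_i$ and all $\zeta_{i+1}-\zeta_i$ are $o(N^2)$. Summing (12) then gives $\zeta_i=o(N^2)$. These estimates are uniform in the circle and the marked points.

At each point of $U'$, the directions of such circles contain a spherical cap of fixed size. So $\zeta=o(N^2)$ on $U'$.

Now let $X$ be axial at any $x\in\bar U$. Apply (11) to both halves of the segment of length $\delta$ centred at $x$. This bounds $\zeta(X)$ above and below by $o(N^2)$. Axial vectors form a cap of fixed size, so the lemma follows. ∎

Lemmas 5 and 6 give $N=o(N)$, a contradiction. So $N=0$ for large $j$. By (10) and (11), $\Pi$ is then parallel along short admissible segments in $U$. Their directions span each tangent space. Thus on $U$,
$$\nabla\Pi=0,\qquad(\nabla K)[\Pi]=0,\qquad\partial(\nabla K)[\Pi]=0. \tag{16}$$

## 6. Continuation of the splitting

Fix a large $j$. Constants may now depend on $j$. Put $\rho=|z|^2$, so that $U=\{\rho>1-\eta^2\}$.

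On $\{0<\rho\le1-\eta^2\}$ we have $d\rho\ne0$ and $d\rho(X_0)=0$. The round Hessian satisfies $\operatorname{Hess}\rho(X_0,X_0)=2|y|^2\ge2\eta^2$ there. By $C^1$ convergence, the $g_j$-Hessian is also positive on $X_0$.

Let $\rho_0\ge0$ be the least number such that $\Pi|_U$ extends to $\{\rho>\rho_0\}$ satisfying (16). It exists because these sets are connected, so the extensions are unique. Suppose $\rho_0>0$.

Extend $\Pi$ smoothly to $\{\rho>0\}$ by parallel transport along the curves $s\mapsto(z_0\cos s,\,y_0\sin s)$, where $|z_0|=|y_0|=1$. For small $\tau>0$, put
$$b_\tau=\max_{\rho\ge\rho_0-\tau}|\nabla\Pi|,\qquad d_\tau=\max_{\rho\ge\rho_0-\tau}|F^\Pi|.$$
For coordinate fields $Y$ we have $\nabla_s\nabla_Y\Pi=\lambda[F(\partial_s,Y),\Pi]$. Integrating from the level $\rho=\rho_0$ gives
$$b_\tau\le C\tau d_\tau. \tag{17}$$

Fix a small $l\le\frac12$, and take $\tau$ much smaller. Let $\rho_0-\tau\le\rho(x)\le\rho_0$. Let $X$ be a unit vector in a fixed small cap around $X_0(x)$, tangent to the level set of $\rho$. The segment of length $l$ centred at $x$ in direction $X$ stays in $\{\rho\ge\rho(x)\}$ and has both ends in $\{\rho>\rho_0\}$.

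Let $P$ be parallel along this segment and equal to $\Pi$ at the start. Then $|P-\Pi|\le b_\tau$ throughout, and $A^P(0)=0$. By (16) at the two ends, $K'[P](0)=0$ and $|K'[P](l)|\le Cb_\tau^2$. So (7) gives
$$\int|(A')^P|^2\le Cb_\tau^2+\int|A^P|^2\le Cb_\tau^2+l^2\int|(A')^P|^2.$$
Hence $|A^P|\le Cb_\tau$, and so $|F(X,\cdot)^\Pi|\le Cb_\tau$ at $x$.

These vectors $X$ span a hyperplane, and a 2-form is determined by its contractions with a hyperplane. Thus $d_\tau\le Cb_\tau$, with $C$ independent of $\tau$. Together with (17), this gives $b_\tau=d_\tau=0$ for small $\tau$.

It remains to extend the other two conditions in (16). Through each point with $\rho_0-\tau<\rho\le\rho_0$ there is an open set of directions whose segments stay in $\{\rho>\rho_0-\tau\}$ and end in $\{\rho>\rho_0\}$. Along such a segment, $G[\Pi]=K''[\Pi]$ is nonnegative and has integral zero, so it vanishes. By (8) and $A^\Pi=0$, also $\partial K''[\Pi]=0$. Integrating from an endpoint gives $K'[\Pi]=0$ and $\partial K'[\Pi]=0$.

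So (16) holds on $\{\rho>\rho_0-\tau\}$, contradicting the choice of $\rho_0$.

Therefore $\Pi$ extends to a parallel projection on the complement of the codimension two sphere $\{z=0\}$. Every loop based in $U$ can be $C^1$-approximated by loops missing that sphere. So the holonomy group lies in $O(m)\times O(r-m)$. This group is not transitive on 2-planes, contrary to our assumption. Theorem C is proved. ∎

## 7. Proof of Theorem B

**Proposition 7.** *Let $S$ be a closed simply connected 4-manifold with $\sec\ge0$, with positive definite intersection form of rank two, and with an effective isometric $T^2$-action. Let $W\to S$ be a Euclidean vector bundle with a metric connection whose curvature vanishes on every 2-plane of zero sectional curvature. Then $p_1(W)\ge0$, and equality implies $w_2(W)=0$.*

*Proof.* By Orlik–Raymond [OR], $Q=S/T^2$ is a polygon with $\chi(S)=4$ vertices. The action is free over its interior. The vertices are the fixed points, and the open sides have circle isotropy. The preimages of the sides are 2-spheres generating $H_2(S)$.

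The polygon has nonnegative curvature, geodesic sides and four right angles. By Gauss–Bonnet it is a flat rectangle. O'Neill's formula then shows that the horizontal distribution is integrable and consists of planes of zero curvature. Exponentiating a horizontal plane over the centre of $Q$ gives a smooth horizontal section $s:Q\to S$. The map
$$\Phi:T^2\times Q\to S,\qquad\Phi(t,x)=t\cdot s(x),$$
restricts on the interior to a diffeomorphism onto a set of full measure.

Let $\ell_i\subset\mathfrak t^*$ be the annihilator of the isotropy algebra of the $i$-th side. Call a smooth map $\mu=(\mu_1,\mu_2):Q\to\mathfrak t^*$ *adapted* if its derivative along the $i$-th side lies in $\ell_i$. Its increments along the four sides form an element $\alpha(\mu)$ of the two-dimensional space
$$\mathcal K=\Big\{(\alpha_i)\in\textstyle\bigoplus\ell_i:\ \sum\alpha_i=0\Big\}.$$
By Stokes' theorem, $\int_Qd\mu_1\wedge d\mu_2$ is the signed area of the quadrilateral with sides $\alpha_i$. So there is a quadratic form $q$ on $\mathcal K$ with
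$$\int_{T^2\times Q}(d\mu_1\wedge dt_1+d\mu_2\wedge dt_2)^2=q(\alpha(\mu)).$$

We identify $q$ by the usual moment polygon computation. A harmonic 2-form $\omega$ on $S$ is invariant, and it has an invariant moment map $\mu$, which is adapted. Then $\int_S\omega^2=q(\alpha(\mu))$. The resulting linear map $H^2(S;\mathbb R)\to\mathcal K$ pulls $q$ back to the intersection form. It is therefore an isomorphism, and $q$ is positive definite.

The bundle $\Phi^*W$ is flat on each slice $\{t\}\times Q$. Trivialize it by parallel transport within the slices, starting from one frame at a fixed point. The connection form is then $\theta=\theta_1dt_1+\theta_2dt_2$.

The mixed part of the curvature is $d_Q\theta$. Over a side, it vanishes on the isotropy algebra of that side. So for each $t$, every matrix entry $\theta_{ab}(t,\cdot):Q\to\mathfrak t^*$ is adapted.

The curvature has no $\Lambda^2T^*Q$ component, so only its mixed part contributes to the Pontryagin form. With $dt$ of total mass one,
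$$4\pi^2\,p_1(W)[S]=\sum_{a<b}\int_{T^2}q\big(\alpha(\theta_{ab}(t,\cdot))\big)\,dt\ \ge\ 0.$$

If equality holds, all increments vanish, so $\theta=0$ over each vertex. Then parallel transport between the poles of each invariant sphere does not depend on the meridian. So $W$ is trivial on these spheres, and $w_2(W)=0$. ∎

*Proof of Theorem B.* Stable classes over $B$ are determined by $w_2$ and $p_1$, and $p_1\equiv w_2^2\pmod2$ [DW].

**(1)⇒(3).** The soul $S$ is homotopy equivalent to $B$. The classes $w_2(TS)$ and $p_1(TS)=3\operatorname{sign}(S)$ are homotopy invariants. So the normal bundle $W$ of $S$ has the same $w_2$ and $p_1$ as $E$.

At a soul, for orthonormal tangent vectors $X,Y$ and orthonormal normal vectors $v,w$,
$$\tfrac94\langle\Omega(X,Y)v,w\rangle^2\le\sec(X,Y)\sec(v,w);$$
see [GW2, §1]. Thus Proposition 7 applies to $W$ and gives (3).

**(3)⇒(2).** Let $L_1,L_2$ be complex line bundles whose Chern classes form an orthonormal basis of $H^2(B;\mathbb Z)$. All line bundles over $B$ are biquotient bundles [DG]. For $a,b\ge0$, the Whitney sum $aL_1\oplus bL_2$ has $p_1=a+b$ and $w_2=(a,b)\bmod2$. These sums realize the trivial class and every stable class with $p_1>0$.

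**(2)⇒(1).** The quotient metric on $(S^3\times S^3\times V)/T^2$ has $\sec\ge0$. Its soul is $B$, on which $T^4/T^2$ acts effectively by isometries.

**The tangent bundle.** Suppose $TB$ had a metric with such a soul. Its normal bundle $W$ would have rank four and $p_1(W)=6$. Its Euler number is the self-intersection number of a generator of $H_4(TB)$, namely $\pm4$. Since $p_1(\Lambda^\pm W)=p_1(W)\pm2e(W)$, one of the bundles $\Lambda^\pm W$ would have $p_1=-2$. This contradicts Proposition 7, applied to the induced connection. ∎
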